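\documentclass[10pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Abelian $t$-modules have uniformly bounded torsion]{Abelian $t$-modules of bounded dimension and rank have bounded torsion over function fields of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

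\begin{document}

\begin{abstract}
Let $E$ be an abelian $t$-module of dimension $n$ and rank $r$ over an extension $L$ of $\bbF_q(\theta)$ of degree $d$. We prove that $\# E(L)_{\tors} \leq q^{C n r^2 d^2 \log(2nrd)}$ for an absolute constant $C$. This is the analogue for $t$-modules of the strong uniform boundedness conjecture for abelian varieties. It holds in every dimension, with no hypothesis of purity, semisimplicity or good reduction, and over any perfect constant field. The proof restricts scalars to a rational function field and then runs a Frobenius descent on heights of subspaces. As a consequence, the function field form of the Morton--Silverman conjecture holds for endomorphisms of $\bbP^n$ given by additive polynomials.
\end{abstract}

\maketitle

Let $q$ be a power of a prime $p$, let $L$ be a field containing $\bbF_q$, and let $\phi$ be an $\bbF_q$-linear endomorphism of $\bbG_a^n$ over $L$. Write $E = (\bbG_a^n, \phi)$, and make $E(L) = L^n$ an $\bbF_q[t]$-module by letting $t$ act as $\phi$. The \emph{motive} $M(E)$ is the $L$-span of the monomials $y_i^{q^j}$ in the coordinates $y_1, \dots, y_n$. It carries commuting operators $tf = f \circ \phi$ and $\tau f = f^q$. We call $E$ \emph{abelian of rank $r$} if $M(E)$ is free of rank $r$ over $L[t]$. If in addition the linear part of $\phi$ is the sum of a given scalar $\theta \in L$ and a nilpotent matrix, then $E$ is an \emph{abelian $t$-module} of dimension $n$ in the sense of Anderson \cite{anderson}. These objects play the role of abelian varieties in the arithmetic of function fields, and those of dimension one are the Drinfeld modules. The strong uniform boundedness conjecture predicts that the torsion of an abelian variety over a number field is bounded in terms of the dimension and the degree of the field. Merel proved this for elliptic curves \cite{merel}. We consider the same question for abelian $t$-modules.

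Most earlier results concern dimension one. Poonen conjectured that the torsion of a Drinfeld module is bounded in terms of the coefficient ring, the rank and the degree of the field. He proved this in rank one, and more generally when there is potential good reduction above a fixed prime \cite{poonen}. In rank two, Drinfeld modular curves give bounds for each primary part of the torsion \cite{poonen, schweizer} and a full bound over $\bbF_2(\theta)$ \cite{pal}; see \cite{sakamoto} for recent progress. In arbitrary rank, Ghioca \cite{ghioca} and Ingram \cite{ingram} obtained bounds that depend on the places of bad reduction.

In higher dimension, Dimitrov showed that each abelian $t$-module has finite torsion over a local field \cite{dimitrov}. For abelian varieties without constant part over function fields of characteristic zero, uniform boundedness was recently proved by Looper and Yap \cite{looper-yap}, and then by Gao and Gu \cite{gao-gu}. We know of no published bound for general abelian $t$-modules that is independent of the coefficients of $\phi$.

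We obtain such a bound by working with the motive directly, without using reduction theory.

\begin{theorem} \label{thm:main}
Let $k$ be a perfect field containing $\bbF_q$, let $\theta$ be transcendental over $k$, and let $L$ be an extension of $k(\theta)$ of degree at most $d$. Let $E = (\bbG_a^n, \phi)$ be abelian of rank $r$ over $L$. Suppose that at least one of the following holds:
\begin{enumerate}
\item[(a)] $E$ is an abelian $t$-module, i.e.\ the linear part of $\phi$ is $\theta$ plus a nilpotent matrix;
\item[(b)] $k = \bbF_q$.
\end{enumerate}
Let $m$ be any positive integer with $q^m > (mn+1)(mnrd+1)$. Then
\[
\# E(L)_{\tors} < q^{2(m+1) n r^2 d^2}.
\]
\end{theorem}

\begin{remark}
Any $m \geq \max(23,\, 4 \log_q (nrd))$ is admissible, which gives the bound in the abstract. For large $q$ one may take $m = 1$. The bound in case (a) does not depend on $k$, so it holds over extensions of $\overline{\bbF}_q(\theta)$. Taking $k$ to be the perfect closure of a rational function field over $\bbF_q$ gives uniform boundedness over every finitely generated extension of $\bbF_q(\theta)$.

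Other coefficient rings are also covered. Let $A$ be the ring of functions regular away from one place on a curve over $\bbF_q$. Choose a non-constant $t \in A$ and let $c$ be the rank of $A$ over $\bbF_q[t]$. An abelian $A$-module of rank $r$ over a degree $d$ extension of the fraction field of $A$ is an abelian $t$-module of rank $cr$ over a degree $cd$ extension of $\bbF_q(\theta)$, with the same torsion points. Poonen's conjecture is therefore the case $n = 1$.
\end{remark}

\begin{remark}
One cannot drop both (a) and (b). If $k = \overline{\bbF}_q$ and $\phi(y) = y^q$, then $E$ is abelian of rank one and every element of $k$ is torsion. The identity map shows that $E$ must be assumed abelian in case (b).
\end{remark}

\begin{remark}
For fixed $r$ and $d$, the exponent in Theorem~\ref{thm:main} is $O(n \log 2n)$. It cannot be made $o(n)$, because of the tensor powers of the Carlitz module \cite{anderson-thakur}. These have rank one and are given by
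\[
\phi(y_1, \dots, y_n) = (\theta y_1 + y_2,\, \dots,\, \theta y_{n-1} + y_n,\, \theta y_n + y_1^q).
\]
Take $n = q^j - 1$ and $a = t^{q^j} - t$, and let $X$ be the unit $\prod_{i=0}^{j-1} (t - \theta^{q^i})$ of $\bbF_q(\theta)[t]/(a)$. Raising the coefficients of $X$ to the $q$th power multiplies it by $(t - \theta^{q^j})/(t - \theta) = (t-\theta)^n$. For a linear functional $\lambda$ on $\bbF_q[t]/(a)$, extended $\bbF_q(\theta)$-linearly, put $y_\lambda = (\lambda((t-\theta)^{i-1} X))_{1 \leq i \leq n}$. Then $\phi(y_\lambda) = y_{\lambda \circ t}$. If $y_\lambda = 0$, then $\lambda$ kills every $t^i X$, so $\lambda = 0$. This produces $q^{n+1}$ torsion points over $\bbF_q(\theta)$. We do not claim that the dependence on $r$ and $d$ is close to optimal.
\end{remark}

The proof rests on a descent, Proposition~\ref{prop:descent}, for which we need three lemmas. Throughout, $k$ is a perfect field containing $\bbF_q$ and $K = k(x)$ is a rational function field. Let $\sigma \colon K^N \to K^N$ raise each coordinate to the $q$th power, and let $T$ be an $N \times N$ matrix over $\bbF_q$. A subspace $A \subseteq K^N$ is the generic fibre of a unique subbundle $\cA \subseteq \cO^N$ on $\bbP^1_k$, and its \emph{height} is the integer $H(A) = -\deg \cA$. We call $A$ \emph{constant} if it has a basis in $k^N$.

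\begin{lemma} \label{lem:height}
Let $A \subseteq K^N$ be a subspace.
\begin{enumerate}
\item[(i)] $H(A) \geq 0$, with equality if and only if $A$ is constant.
\item[(ii)] $H(A + TA + \dots + T^j A) \leq (j+1) H(A)$ for all $j \geq 0$.
\item[(iii)] Let $Z = \{z \in K^N : \sigma^m z \in A\}$ and $e = \dim A - \dim Z$. Then $e \geq 0$ and $q^m H(Z) \leq (e+1) H(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every vector bundle on the projective line over a field is a sum of line bundles \cite{hazewinkel-martin}. The summands of a subsheaf of a trivial bundle have degree at most $0$, and (i) follows.

For (ii), consider the map $\cA^{j+1} \to \cO^N$ given by $(s_i) \mapsto \sum T^i s_i$. Its kernel is a subsheaf of a trivial bundle, so has degree at most $0$. Hence its image, and also the saturation of its image, has degree at least $(j+1) \deg \cA$.

For (iii), put $Q = q^m$ and let $F$ be the absolute $Q$-power Frobenius of $\bbP^1_k$. Let $\cZ$ be the subbundle attached to the subspace $Z$, and write
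\[
\cO^N / \cZ = \cO(h_1) \oplus \dots \oplus \cO(h_s), \qquad h_1 \geq \dots \geq h_s \geq 0, \qquad \textstyle\sum h_i = H(Z).
\]
If $s = 0$, then $Z = A = K^N$ and there is nothing to prove. The generic fibre of $F^* \cZ \subseteq \cO^N$ is spanned by $\sigma^m Z$, so $F^* \cZ \subseteq \cA$. Thus $e \geq 0$, and $\cS = \cA / F^* \cZ$ is a subbundle of $\bigoplus \cO(Q h_i)$ of rank $e$ and degree $Q H(Z) - H(A)$.

The generic fibre of the summand $\cO(Q h_1)$ is spanned by the class of $\sigma^m z$ for some $z \notin Z$. Since $\sigma^m z \notin A$, this summand meets $\cS$ trivially. So $\cS$ injects into $\bigoplus_{i \geq 2} \cO(Q h_i)$. Taking $e$th exterior powers gives
\[
Q H(Z) - H(A) \leq Q (h_2 + \dots + h_{e+1}) \leq \frac{e}{e+1}\, Q H(Z). \qedhere
\]
\end{proof}

From now on, the degree of a rational function means its degree in $t$, that is, the order of its pole at $t = \infty$. Let $R \subset K(t)$ be the valuation ring of functions of degree at most $0$. Let $f \mapsto f^{(i)}$ be the endomorphism of $K(t)$ that fixes $t$ and raises elements of $K$ to the power $q^i$. It preserves degrees.

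A \emph{$\tau$-space} is a $K(t)$-vector space $V$ of finite dimension $\rho \geq 1$ with an additive map $\tau$ such that $\tau(fv) = f^{(1)} \tau v$ and $\tau V$ spans $V$. Thus $\tau$ takes bases to bases. We call $V$ \emph{simple} if it has no $\tau$-stable subspace other than $0$ and $V$. A change of basis multiplies the determinant of the matrix of $\tau$ by $f^{(1)}/f$ for some $f \in K(t)^\times$. The degree $\mu(V)$ of this determinant is therefore independent of the basis. The determinant of the matrix of $\tau^i$ has degree $i \mu(V)$.

Each $R$-lattice $\Lambda \subset V$ defines a \emph{degree function} $\deg v = \inf\{j \in \bbZ : v \in t^j \Lambda\}$. We call it \emph{$b$-bounded} if $\deg \tau v \leq \deg v + b$ for all $v$. For a $K[t]$-lattice $M \subset V$, put
\[
M_j = \{v \in M : \deg v \leq j\}.
\]
The pair $(M, \Lambda)$ is a vector bundle on $\bbP^1_K$. Splitting it gives a \emph{reduced basis}: a $K[t]$-basis $e_1, \dots, e_\rho$ of $M$, with degrees $a_1 \leq \dots \leq a_\rho$, such that $\deg \sum f_i e_i = \max_i (\deg f_i + a_i)$ for all $f_i \in K(t)$. Consequently,
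\begin{equation} \label{eq:basis}
\text{the vectors } t^l e_i \text{ with } 0 \leq l \leq j - a_i \text{ form a $K$-basis of } M_j.
\end{equation}
If $M$ is $\tau$-stable, we call a $K$-linear map $\pi \colon M \to K^N$ \emph{equivariant} if $\pi \tau = \sigma \pi$ and $\pi t = T \pi$.

\begin{lemma} \label{lem:spread}
If $V$ is simple, $M$ is $\tau$-stable and $\deg$ is $b$-bounded, then $a_\rho - a_1 \leq (\rho - 1) b$.
\end{lemma}

\begin{proof}
Suppose that $a_{i+1} > a_i + b$. For $j \leq i$, the vector $\tau e_j$ lies in $M$ and has degree less than $a_{i+1}$. By \eqref{eq:basis}, it lies in the span of $e_1, \dots, e_i$. This span is then $\tau$-stable, contrary to simplicity.
\end{proof}

\begin{lemma} \label{lem:root}
Let $M$ be $\tau$-stable, let $\deg$ be $b$-bounded, and let $\pi \colon M \to K^N$ be equivariant and injective on $M_{mb\rho}$. If $w \in M_0$ and $\pi(w) \in \sigma^m (K^N)$, then $w \in \tau^m V$.
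\end{lemma}

\begin{proof}
In a reduced basis, the $(i,j)$ entry of the matrix of $\tau^m$ is a polynomial of degree at most $mb + a_j - a_i$, and the $i$th coordinate of $w$ is a polynomial of degree at most $-a_i$. Let $\Delta \neq 0$ be the determinant of this matrix, and write $w = \sum_j c_j \tau^m e_j$ with $c_j \in K(t)$. By Cramer's rule, the $\Delta c_j$ are polynomials and
\begin{equation} \label{eq:cramer}
\deg \Delta \leq mb\rho, \qquad \deg (\Delta c_j) \leq mb(\rho - 1) - a_j.
\end{equation}

Put $Q = q^m$. For a power $P$ of $p$, let $K_P = k(x^P)$. This is the field of $P$th powers in $K$, because $k$ is perfect. It suffices to show that every $c_j$ lies in $K_Q(t)$, since this field is the image of $f \mapsto f^{(m)}$. Suppose inductively that every $c_j$ lies in $K_P(t)$, where $P < Q$. Let $\partial$ be the derivation of $K_P(t)$ over $k(t)$ with $\partial(x^P) = 1$. Its kernel is $K_{pP}(t)$, which contains $K_Q$.

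Let $g \in K_P[t]$ be the monic least common denominator of the $c_j$, and put $u_j = g c_j \in K_P[t]$. Since $g$ divides $\Delta$ in $K[t]$, the bounds \eqref{eq:cramer} hold for $g$ and $u_j$ in place of $\Delta$ and $\Delta c_j$. Applying $\pi$ to $g w = \sum u_j \tau^m e_j$ gives
\[
g(T)\, \pi(w) = \sum_j u_j(T)\, \sigma^m \pi(e_j).
\]
The entries of $T$, $\pi(w)$ and $\sigma^m \pi(e_j)$ lie in $K_Q$. Applying $\partial$ to each coordinate therefore shows that $\pi$ kills
\[
z = (\partial g)\, w - \sum_j (\partial u_j)\, \tau^m e_j.
\]
The degree bounds give $z \in M_{mb\rho}$, so $z = 0$. On the other hand, $z = -g \sum_j (\partial c_j)\, \tau^m e_j$. Hence $\partial c_j = 0$ and $c_j \in K_{pP}(t)$ for all $j$, which completes the induction.
\end{proof}

\begin{proposition} \label{prop:descent}
Let $b$ and $m$ be positive integers, and let $V$ be a simple $\tau$-space of dimension $\rho$ that has a $b$-bounded degree function. Suppose that
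\[
q^m > (mb+1)(mb\rho+1) \qquad \text{and} \qquad N \geq 2(m+1) b \rho^2,
\]
and that some $\tau$-stable $K[t]$-lattice in $V$ has an equivariant surjection onto $K^N$. Then $V$ has a basis in which the matrix of $\tau$ has entries in $k[t]$. If $k = \bbF_q$, then moreover $\mu(V) = 0$.
\end{proposition}

\begin{proof}
Consider all triples $(M, \pi, \deg)$ in which $M \subset V$ is a $\tau$-stable $K[t]$-lattice, $\pi \colon M \to K^N$ is an equivariant surjection, and $\deg$ is a $b$-bounded degree function. Put $\nu = \rho(1 + (m + \rho - 1)b)$, and call a triple \emph{normalized} if
\[
\nu \leq \dim M_0 < \nu + \rho.
\]
By \eqref{eq:basis}, any triple becomes normalized after a suitable integer is added to $\deg$. Choose a normalized triple for which $H(\pi M_0)$ is as small as possible, and take a reduced basis $e_1, \dots, e_\rho$ of $M$.

\smallskip
\emph{Step 1: $a_\rho \leq -mb$, and $\pi$ is injective on $M_{mb\rho}$.} We have $\nu \leq \dim M_0 \leq \rho(1 - a_1)$, so $a_1 \leq -(m + \rho - 1)b$. Lemma~\ref{lem:spread} gives $a_\rho \leq -mb$. It follows that $\sum a_i = \rho - \dim M_0 > -\nu$.

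The kernel of $\pi$ is also a $\tau$-stable lattice. Let $a_1^* \leq \dots \leq a_\rho^*$ be the degrees of a reduced basis for it. For large $j$, the space $M_j$ surjects onto $K^N$, so counting dimensions with \eqref{eq:basis} gives $\sum a_i^* = N + \sum a_i > N - \nu$. By Lemma~\ref{lem:spread},
\[
a_1^* > \frac{N - \nu}{\rho} - (\rho - 1) b \geq 2mb\rho - mb + 2b - 1 > mb\rho.
\]
Every nonzero element of $\ker \pi$ has degree at least $a_1^*$, so the claim follows.

\smallskip
\emph{Step 2: a second triple.} Define
\[
M' = \{v \in V : \tau^m v \in M \text{ and } \pi(\tau^m v) \in \sigma^m(K^N)\}.
\]
Define $\pi' \colon M' \to K^N$ by $\sigma^m \pi'(v) = \pi(\tau^m v)$, and put $\deg' v = \deg \tau^m v$ for $v \in V$.

Since $T$ has entries in $\bbF_q$, we have $f^{(m)}(T)\, \sigma^m = \sigma^m f(T)$ for $f \in K[t]$. So $M'$ is a $\tau$-stable $K[t]$-module containing $M$, and $\pi'$ is an equivariant extension of $\pi$. In particular, $\pi'$ is surjective.

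To see that $M'$ is a lattice, let $\Delta \in K[t]$ be the determinant of the matrix of $\tau^m$, and put $\Delta_1(t) = \Delta(t^{q^m})$. Then $\Delta_1^{(m)} = \Delta^{q^m}$. If $v = \sum f_j e_j$ lies in $M'$, then $\Delta f_j^{(m)} \in K[t]$ by Cramer's rule. Hence $(\Delta_1 f_j)^{(m)}$ is a polynomial, and so is $\Delta_1 f_j$. Thus $M' \subseteq \Delta_1^{-1} M$.

The set $\{v : \deg' v \leq 0\}$ is an $R$-module, and it contains an $R$-lattice because $\deg' \leq \deg + mb$. If $v = \sum f_j e_j$ belongs to it, then $\sum f_j^{(m)} \tau^m e_j$ lies in a fixed $R$-lattice, so the degrees of the $f_j$ are bounded above. The set is therefore an $R$-lattice, and $\deg'$ is its degree function. Clearly $\deg'$ is $b$-bounded. So $(M', \pi', \deg')$ is a triple. We write $M'_j$ for its filtration by $\deg'$.

\smallskip
\emph{Step 3: $\pi M_0$ is constant.} Let $Z = \{z \in K^N : \sigma^m z \in \pi M_0\}$. The map $\pi'$ sends $M'_0$ into $Z$. It is injective there, because $\tau^m$ is injective and $\pi$ is injective on $M_0$. It is also surjective onto $Z$. Indeed, if $\sigma^m z = \pi(w)$ with $w \in M_0$, then $w = \tau^m v$ by Lemma~\ref{lem:root}, and $v$ is an element of $M'_0$ with $\pi'(v) = z$. Hence $\dim M'_0 = \dim Z$, and this is at most $\dim M_0$ by Lemma~\ref{lem:height}(iii).

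Also, $M'_0$ contains $M_{-mb}$. By Step 1, the latter space contains all the $e_i$ and has codimension $mb\rho$ in $M_0$. So $\dim M_0 - \dim Z \leq mb\rho$, and Lemma~\ref{lem:height}(iii) gives
\[
H(Z) \leq q^{-m} (mb\rho + 1)\, H(\pi M_0).
\]

Since $M'_0$ spans $V$ over $K(t)$, it contains a reduced basis of $M'$, by \eqref{eq:basis}. Thus for $j \geq 0$ the space $M'_j$ equals $M'_0 + t M'_0 + \dots + t^j M'_0$ and has dimension $\dim M'_0 + j\rho$. Let $j \geq 0$ be least with $\dim M'_j \geq \nu$. As $\nu - mb\rho \leq \dim M'_0 < \nu + \rho$, we have $j \leq mb$, and the triple $(M', \pi', \deg' - j)$ is normalized. By minimality and Lemma~\ref{lem:height}(ii),
\[
H(\pi M_0) \leq H(\pi' M'_j) \leq (mb+1) H(Z) \leq \frac{(mb+1)(mb\rho+1)}{q^m}\, H(\pi M_0).
\]
The fraction is less than $1$, so $H(\pi M_0) = 0$.

\smallskip
\emph{Step 4: conclusion.} For $j \leq 0$ we have $M_{j-1} = \{v \in M_j : tv \in M_j\}$. Since $\pi$ is injective on $M_1$, this gives $\pi M_{j-1} = \{z \in \pi M_j : Tz \in \pi M_j\}$. By descending induction, $\pi M_j$ is constant for every $j \leq 0$.

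The $e_i$ with $a_i = j$ give a basis of $M_j/(M_{j-1} + t M_{j-1})$. For each $j \leq 0$, replace them by elements of $M_j$ that give a basis of this quotient and have images in $k^N$. By induction on $j$, the new vectors $t^l e_i$ with $0 \leq l \leq j - a_i$ span $M_j$ for every $j \in \bbZ$. So \eqref{eq:basis} still holds, and the new $e_i$ form a $K[t]$-basis of $M$. Now $\tau e_j \in M_b$, and $\pi(\tau e_j) = \sigma \pi(e_j)$ lies in $k^N$. The images under $\pi$ of the basis vectors $t^l e_i$ of $M_b$ are linearly independent vectors in $k^N$. Hence the coordinates of $\tau e_j$ in this basis lie in $k$. This proves the first assertion.

If $k = \bbF_q$, then $\pi M_0$ is $\sigma$-stable. Since $\pi$ is injective on $M_b$, we get $\tau M_0 \subseteq M_0$. So the matrices of all the iterates $\tau^i$ have polynomial entries of bounded degree. Their determinants have degree $i\mu(V)$, and hence $\mu(V) = 0$.
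\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\theta = x^{p^e}$ with $x \in L$ and $e$ maximal. Since $k$ is perfect and $x$ is not a $p$th power in $L$, the field $L$ is separable over $K = k(x)$, of degree at most $d$. In particular, $L$ is spanned over $K$ by $q^i$th powers, for every $i$.

Put $M = M(E)$ and $V = M \otimes_{K[t]} K(t) = M \otimes_{L[t]} L(t)$. The $K$-span $K\tau M$ of $\tau M$ equals its $L$-span, and consists of the elements of $M$ with no linear term. It is an $L[t]$-submodule. The quotient $M/K\tau M$ has dimension $n$ over $L$, and $t$ acts on it through the linear part of $\phi$. So $V$ is a $\tau$-space of dimension at most $rd$ over $K(t)$. In any $L(t)$-basis of $V$, the determinant of the matrix of $\tau$ has degree $n$.

We first construct a degree function. Let $R_L = L \otimes_K R$ be the valuation ring of $L(t)$ at $t = \infty$. Let $W_j \subset M$ be the $L$-span of the monomials $y_i^{q^l}$ with $l \leq j$, and put $\Lambda_j = R_L W_j$. Choose $\ell \geq 1$ so that the components of $\phi$ lie in $W_\ell$. Then $t W_j \subseteq W_{j + \ell}$. For all large $j$, the module $\Lambda_j$ is an $R_L$-lattice, and
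\[
\Lambda_{j+1} = R_L W_0 + R_L\, \tau \Lambda_j, \qquad W_0 \subseteq t^{-1} \Lambda_{j+1}.
\]
Nakayama's lemma gives $\Lambda_{j+1} = R_L\, \tau \Lambda_j$. So $\Lambda = \Lambda_j$, for $j$ large, satisfies $\Lambda \subseteq R_L\, \tau \Lambda$ and $t \Lambda \subseteq R_L\, \tau^\ell \Lambda$. The length of $R_L\, \tau\Lambda / \Lambda$ over $R_L$ is the degree of the determinant of $\tau$ over $L(t)$, which is $n$. Finally, $\Lambda$ is also an $R$-lattice, and $R\, \tau^\ell \Lambda = R_L\, \tau^\ell \Lambda$ because $L$ is spanned over $K$ by $q^\ell$th powers. Thus
\begin{equation} \label{eq:lattice}
\tau \Lambda \subseteq t^n \Lambda \qquad \text{and} \qquad t \Lambda \subseteq R\, \tau^\ell \Lambda.
\end{equation}

Choose a maximal chain $0 = V_0 \subsetneq V_1 \subsetneq \dots \subsetneq V_s = V$ of $\tau$-stable $K(t)$-subspaces. The quotients $U_i = V_i/V_{i-1}$ are simple $\tau$-spaces, and their dimensions $\rho_i$ have sum at most $rd$. In an $R$-basis of $\Lambda$ adapted to the chain, the matrices of $\tau$ and $\tau^\ell$ are block triangular. By \eqref{eq:lattice}, the entries of the first have degree at most $n$, and the entries of the inverse of the second have degree at most $-1$. The diagonal blocks show that each $U_i$ has an $n$-bounded degree function and that $\ell \mu(U_i) \geq \rho_i$. In particular,
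\begin{equation} \label{eq:positive}
\mu(U_i) > 0.
\end{equation}

Now let $Y \subseteq E(L)$ be a finite $\bbF_q[t]$-submodule, with $\bbF_q$-basis $P_1, \dots, P_N$. Write $\phi(P_i) = \sum_j T_{ij} P_j$ with $T_{ij} \in \bbF_q$, and define
\[
\pi \colon M \to K^N, \qquad \pi(f) = \bigl( \Tr_{L/K} f(P_i) \bigr)_{1 \leq i \leq N}.
\]
This map is equivariant, since the trace commutes with $q$th powers. Every $\sigma$-stable subspace of $K^N$ has a basis in $\bbF_q^N$, because $\sigma$ must fix its reduced echelon basis. So if $\pi$ were not surjective, there would be a nonzero $P \in Y$ with $\Tr_{L/K} f(P) = 0$ for all $f \in M$. This is impossible, since $f(P)$ takes every value in $L$ and $L/K$ is separable.

The subspaces $B_i = \pi(M \cap V_i)$ are stable under $\sigma$ and $T$. We may therefore identify $B_i/B_{i-1}$ with $K^{N_i}$ so that $\sigma$ acts on coordinates and $T$ acts by a matrix over $\bbF_q$. Then $\sum N_i = N$, and $\pi$ induces an equivariant surjection onto $K^{N_i}$ from the $\tau$-stable lattice $(M \cap V_i)/(M \cap V_{i-1})$ in $U_i$.

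Suppose that $N_i \geq 2(m+1) n \rho_i^2$ for some $i$. Then Proposition~\ref{prop:descent} applies to $U_i$ with $b = n$. In case (b), it gives $\mu(U_i) = 0$, which contradicts \eqref{eq:positive}.

In case (a), take a $K[t]$-basis of $M$ adapted to the chain. Up to a factor in $K^\times$, the determinant of the matrix of $\tau$ is the characteristic polynomial over $K$ of $t$ on $M/K\tau M$. This is a power of $t - \theta$. So the $i$th diagonal block has determinant $c\,(t - \theta)^{\mu(U_i)}$ with $c \in K^\times$. Comparing with the basis given by Proposition~\ref{prop:descent}, we find
\[
c\,(t - \theta)^{\mu(U_i)} = g \cdot f^{(1)}/f \qquad \text{for some nonzero } g \in k[t] \text{ and } f \in K(t).
\]
On each side, count zeros minus poles, with multiplicity, at the points of $\overline{K}$ that are transcendental over $k$. The left side gives $\mu(U_i)$. The right side gives $0$, because the zeros and poles of $f^{(1)}$ are the $q$th powers of those of $f$. This again contradicts \eqref{eq:positive}.

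Hence $N < 2(m+1) n \sum \rho_i^2 \leq 2(m+1) n r^2 d^2$. Any finite set of torsion points generates a finite submodule $Y$, so the theorem follows.
\end{proof}

\begin{remark}
The argument uses vector bundles on two different projective lines. On the $t$-line, Lemma~\ref{lem:spread} is the familiar fact that a very unstable shtuka is reducible; see \cite{lafforgue}. Applied to $\ker \pi$, it shows that a large torsion module detects all elements of small degree in the motive. On the $x$-line, Lemma~\ref{lem:height}(ii) is a function field form of the subadditivity of heights of subspaces; see \cite{struppeck-vaaler}. Taking a preimage under $\tau^m$ divides the height by $q^m$, up to a factor linear in the dimension lost. Multiplying by powers of $t$ restores the dimension at a cost that is again linear in $m$, because $t$ acts on rational torsion points by a constant matrix. The lattice at $t = \infty$ may change at each step, which is why purity is not needed. Taking the trace to $K$ removes any dependence on the genus of $L$.
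\end{remark}

The torsion points of $E$ are exactly the preperiodic points of $\phi$, so case (b) has a consequence in arithmetic dynamics. Morton and Silverman \cite{morton-silverman} conjectured that the number of rational preperiodic points of an endomorphism of $\bbP^n$ of degree at least two over a number field is bounded in terms of $n$, the degree of the map and the degree of the field. Doyle and Poonen \cite{doyle-poonen} proved function field versions for the maps $z^D + c$. We obtain the following case, in every dimension.

\begin{corollary}
Let $L$ be an extension of $\bbF_p(\theta)$ of degree at most $d$. Let $f$ be an endomorphism of $\bbP^n$ over $L$ of degree $D \geq 2$ whose restriction to $\bbA^n$ is $y \mapsto \phi(y) + c$, where the components of $\phi$ are additive polynomials and $c \in L^n$. Then the number of preperiodic points of $f$ in $\bbP^n(L)$ is bounded in terms of $p$, $n$, $D$ and $d$.
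\end{corollary}

\begin{proof}
Take $q = p$. The largest degree of a component of $\phi$ is $D$, so $D = p^\ell$ with $\ell \geq 1$. Let $C$ be the matrix of coefficients of $y_1^D, \dots, y_n^D$ in $\phi$. On the hyperplane at infinity, $f$ is the map $y \mapsto C y^{[D]}$, where $[D]$ raises every entry to the $D$th power. Since $f$ is a morphism, $C$ is invertible.

For $l \geq 0$ and $0 \leq j < \ell$, the $n$ polynomials $t^l y_i^{p^j}$ have degree $p^{j + l\ell}$ in $y$, and their coefficients in that degree form an invertible matrix. So the $y_i^{p^j}$ with $j < \ell$ form an $L[t]$-basis of the motive, and $E = (\bbG_a^n, \phi)$ is abelian of rank $n\ell$. If $y, y' \in L^n$ are preperiodic for $f$, then $\phi^i(y - y') = f^i(y) - f^i(y')$ takes finitely many values, so $y - y' \in E(L)_{\tors}$. Theorem~\ref{thm:main}(b) therefore bounds the number of preperiodic points in $\bbA^n(L)$.

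By Lang's theorem \cite{lang}, the solutions $G \in \GL_n$ of $C G^{[D]} = G$ form a torsor under the finite group $\GL_n(\bbF_D)$. So there is a solution over an extension $L'/L$ of degree at most $\# \GL_n(\bbF_D)$. In the coordinates $z = G^{-1} y$, the map at infinity becomes $z \mapsto z^{[D]}$. Its preperiodic points in $\bbP^{n-1}(L')$ are the points defined over the constant field of $L'$, and this field has at most $p^{d [L':L]}$ elements.
\end{proof}

\begin{thebibliography}{And86}

\bibitem[And86]{anderson}
G.~W. Anderson.
\newblock $t$-motives.
\newblock {\em Duke Math. J.}, 53(2):457--502, 1986.

\bibitem[AT90]{anderson-thakur}
G.~W. Anderson and D.~S. Thakur.
\newblock Tensor powers of the {C}arlitz module and zeta values.
\newblock {\em Ann. of Math. (2)}, 132(1):159--191, 1990.

\bibitem[Dim16]{dimitrov}
V.~Dimitrov.
\newblock Finiteness of local torsion for abelian $t$-modules.
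\newblock arXiv:1603.03789, 2016.

\bibitem[DP20]{doyle-poonen}
J.~R. Doyle and B.~Poonen.
\newblock Gonality of dynatomic curves and strong uniform boundedness of preperiodic points.
\newblock {\em Compos. Math.}, 156(4):733--743, 2020.

\bibitem[GG26]{gao-gu}
Z.~Gao and K.~Gu.
\newblock Uniformity in rational torsion and small points on abelian varieties.
\newblock arXiv:2608.22285, 2026.

\bibitem[Ghi07]{ghioca}
D.~Ghioca.
\newblock The {L}ehmer inequality and the {M}ordell--{W}eil theorem for {D}rinfeld modules.
\newblock {\em J. Number Theory}, 122(1):37--68, 2007.

\bibitem[HM82]{hazewinkel-martin}
M.~Hazewinkel and C.~F. Martin.
\newblock A short elementary proof of {G}rothendieck's theorem on algebraic vectorbundles over the projective line.
\newblock {\em J. Pure Appl. Algebra}, 25(2):207--211, 1982.

\bibitem[Ing12]{ingram}
P.~Ingram.
\newblock The filled {J}ulia set of a {D}rinfeld module and uniform bounds for torsion.
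\newblock arXiv:1210.3059, 2012.

\bibitem[Laf97]{lafforgue}
L.~Lafforgue.
\newblock Chtoucas de {D}rinfeld et conjecture de {R}amanujan--{P}etersson.
\newblock {\em Ast\'erisque}, 243, 1997.

\bibitem[Lan56]{lang}
S.~Lang.
\newblock Algebraic groups over finite fields.
\newblock {\em Amer. J. Math.}, 78:555--563, 1956.

\bibitem[LY26]{looper-yap}
N.~Looper and J.~W. Yap.
\newblock Uniform boundedness of small points on abelian varieties over function fields.
\newblock arXiv:2603.23396, 2026.

\bibitem[Mer96]{merel}
L.~Merel.
\newblock Bornes pour la torsion des courbes elliptiques sur les corps de nombres.
\newblock {\em Invent. Math.}, 124:437--449, 1996.

\bibitem[MS94]{morton-silverman}
P.~Morton and J.~H. Silverman.
\newblock Rational periodic points of rational functions.
\newblock {\em Internat. Math. Res. Notices}, (2):97--110, 1994.

\bibitem[P\'al10]{pal}
A.~P\'al.
\newblock On the torsion of {D}rinfeld modules of rank two.
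\newblock {\em J. Reine Angew. Math.}, 640:1--45, 2010.

\bibitem[Poo97]{poonen}
B.~Poonen.
\newblock Torsion in rank 1 {D}rinfeld modules and the uniform boundedness conjecture.
\newblock {\em Math. Ann.}, 308(4):571--586, 1997.

\bibitem[Sak26]{sakamoto}
R.~Sakamoto.
\newblock Rational points on {D}rinfeld modular curves of prime level.
\newblock arXiv:2610.25706, 2026.

\bibitem[Sch03]{schweizer}
A.~Schweizer.
\newblock On the uniform boundedness conjecture for {D}rinfeld modules.
\newblock {\em Math. Z.}, 244(3):601--614, 2003.

\bibitem[SV90]{struppeck-vaaler}
T.~Struppeck and J.~D. Vaaler.
\newblock Inequalities for heights of algebraic subspaces and the {T}hue--{S}iegel principle.
\newblock In {\em Analytic Number Theory}, volume~85 of {\em Progr. Math.}, pages 493--528. Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
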